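\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,parskip}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{remark}
\newtheorem{rks}[thm]{Remarks}
\newtheorem*{exs*}{Examples}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}

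\begin{document}

\title{The optimal error term in Harris's formula for non-normal towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $G$ be a uniform pro-$p$ group, let $G_n=G^{p^n}$, and let $H$ be a closed subgroup of codimension $m$. We prove that the coinvariants of a finitely generated Iwasawa module $M$ under $HG_n$ have dimension $\rank(M)\,|G:HG_n|+O(p^{(m-1+\varepsilon)n})$, provided that the Lie algebra $\h$ of $H$ has trivial generic stabiliser on $(\g/\h)^*$. This covers all tori and all unipotent subgroups of semisimple groups. The exponent $m-1$ is optimal, and our hypothesis is necessary and sufficient for the uniform version of the estimate. We also give an explicit power saving whenever $\h$ contains no non-zero ideal of $\g$, and deduce bounds for Betti numbers in non-normal towers of covers.
\end{abstract}

\tableofcontents

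\section{Introduction and motivation}

Let $p$ be any prime and let $G$ be a uniform pro-$p$ group of dimension $d\geq 1$. For $n\geq 0$, set $G_n=G^{p^n}$. Let $\cO$ be $\Fp$ or $\Zp$, and write $\dim$ for the dimension of an $\Fp$-vector space or the rank of a $\Zp$-module accordingly. The Iwasawa algebra $\cO[[G]]$ is a Noetherian domain, so each finitely generated $\cO[[G]]$-module $M$ has a rank. A theorem of Harris \cite{harris} (see also \cite[Theorem 2.1]{BLLS}) recovers this rank from the coinvariants of $M$:
\begin{equation}\label{eqn: harris}
\dim M_{G_n}=|G:G_n|\left(\rank(M)+O(p^{-n})\right).
\end{equation}
The error term in \eqref{eqn: harris} is the source of the power savings of Calegari and Emerton for multiplicities of automorphic forms \cite{CE}, and of Bergeron, Linnell, L\"uck and Sauer for Betti numbers in $p$-adic analytic towers \cite{BLLS}.

\subsection{Non-normal towers}

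Many towers of interest, such as the congruence subgroups $\Gamma_0(p^n)$ and $\Gamma_1(p^n)$, do not shrink to the identity. They have the form $HG_n$ for a closed subgroup $H\leq G$. If $H$ has codimension $m$, then $|G:HG_n|$ is a constant multiple of $p^{mn}$ for large $n$. This paper is concerned with the following problem.

\begin{quote}
\emph{For which $H$ does Harris's formula hold along the tower $HG_n$, with the same exponent in the error term?}
\end{quote}

The proof of \eqref{eqn: harris} takes place in the commutative graded ring of $\Fp[[G]]$, and it cannot be adapted directly. Indeed, if $G$ is commutative and $H\neq 1$, then the torsion module $\cO[[G/H]]$ shows that there is no saving at all.

The closest earlier results concern the diagonal torus. Suppose first that $G$ is a principal congruence subgroup of $SL_2(\Zp)$ and $H$ is its diagonal subgroup, so that $m=2$ and one hopes for an error of size about $p^n$. Marshall \cite[Proposition 5]{marshall-GL2} obtained an error of size essentially $p^{4n/3}$, which gave a power saving for cohomological forms on $GL_2$ in the weight aspect. He later extended his method to give a power saving for the diagonal torus of $SL_N(\Zp)$ \cite{marshall-GL3}. Hu \cite[Theorem 1.2]{hu} improved $p^{4n/3}$ to $np^n$ for those torsion modules which are dual to admissible representations of $GL_2(\Qp)$. His proof rests on the classification and deformation theory of these representations, so it does not apply to general modules or to general groups. For algebraic representations of products of $SL_2(\Zp)$ in characteristic $0$, a sharp analogue of \eqref{eqn: harris} is due to Fu \cite{fu}.

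\subsection{The stabiliser condition}\label{subsec: stabiliser}

Let $\h\subseteq\g$ be the $\Qp$-Lie algebras of $H\leq G$, and let $\h^\perp\subseteq\g^*$ be the annihilator of $\h$. The stabiliser in $\h$ of a functional $\xi\in\h^\perp$ is the subalgebra
$$\h_\xi=\{X\in\h:\xi([X,Y])=0\text{ for all }Y\in\g\}.$$
Our main hypothesis on $H$ will be:
\begin{equation}\tag{free}\label{free}
\h_\xi=0\text{ for some non-zero }\xi\in\h^\perp.
\end{equation}
The condition $\h_\xi=0$ is Zariski-open in $\xi$, so \eqref{free} can be tested over $\overline{\mathbb{Q}}_p$. It passes from $H$ to its closed subgroups.

\begin{exs*}
$ $
\begin{enumerate}[label=(\roman*)]
\item If $\h=\Qp X$ is not an ideal of $\g$, choose $Y$ with $[X,Y]\notin\h$, and then $\xi\in\h^\perp$ with $\xi([X,Y])\neq0$. This verifies \eqref{free}.
\item Let $\g$ be semisimple, and identify $\g^*$ with $\g$ by the Killing form. A Cartan subalgebra satisfies \eqref{free}: over $\overline{\mathbb{Q}}_p$, take $\xi$ to be a sum of simple root vectors. So does the nilradical of a Borel subalgebra: take $\xi$ to be a regular semisimple element of that Borel subalgebra. Hence all tori and all unipotent subgroups satisfy \eqref{free}, in semisimple groups over any finite extension of $\Qp$.
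\item The subalgebra $\mathfrak{so}_N\subseteq\mathfrak{sl}_N$ satisfies \eqref{free}: take $\xi$ to be a regular diagonal matrix.
\end{enumerate}
\end{exs*}

\subsection{The optimal error term}

\begin{letterthm}[Theorem \ref{thm: harris}]\label{letterthm: A}
Suppose that $H$ satisfies \eqref{free}, and let $M$ be a finitely generated $\cO[[G]]$-module. Then, for all $\varepsilon>0$ and $k\geq1$,
$$\dim M_{HG_n}=\rank(M)\,|G:HG_n|+O(p^{(m-1+\varepsilon)n}),\qquad \dim H_k(HG_n,M)=O(p^{(m-1+\varepsilon)n}).$$
\end{letterthm}

There is no pair $(G,H)$ for which the exponent $m-1$ can be lowered, and in general $\varepsilon$ cannot be omitted: see Remarks \ref{rks: sharpness}.

Our estimates are uniform in the module. For $0\neq\alpha\in\Fp[[G]]$, let $\ord(\alpha)$ be the largest integer $s$ such that $\alpha$ lies in the $s$th power of the maximal ideal. It plays the role of the degree of a polynomial, and statement (b) below can be read as a non-commutative Schwartz--Zippel inequality. In this uniform form, the problem above has a complete answer.

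\begin{letterthm}[Theorem \ref{thm: equivalence}]\label{letterthm: B}
For a closed subgroup $H\leq G$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $H$ satisfies \eqref{free}.
\item For each $\varepsilon>0$ there exists $C$ such that, for all $n$ and all $0\neq\alpha\in\Fp[[G]]$, the kernel of $\alpha$ on $\Fp[HG_n\backslash G]$ has dimension at most $C\ord(\alpha)\,p^{(m-1+\varepsilon)n}$.
\item For each $\varepsilon>0$ and all sufficiently large $n$, every $0\neq\alpha\in\Fp[[G]]$ which annihilates $\Fp[HG_n\backslash G]$ has $\ord(\alpha)\geq p^{(1-\varepsilon)n}$.
\end{enumerate}
\end{letterthm}

\subsection{Larger subgroups and Betti numbers}

When \eqref{free} fails, we can iterate the passage to a stabiliser. Define the \emph{depth} of $H$ to be the least $r\geq0$ for which there is a chain
$$\h=\h^0\supseteq\h^1\supseteq\dots\supseteq\h^{r+1}=0,\qquad \h^{k+1}=(\h^k)_{\xi_k}\ \text{ with }\ 0\neq\xi_k\in(\h^k)^\perp.$$
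Depth $0$ is the condition \eqref{free}. An ideal of $\g$ contained in $\h$ lies in every $\h_\xi$, while if $\h$ is not an ideal then $\h_\xi\neq\h$ for some $\xi$. So the depth is finite if and only if $\h$ contains no non-zero ideal of $\g$. A Borel subgroup of a semisimple group has depth at most $1$, since the centraliser of a regular nilpotent element consists of nilpotent elements.

\begin{letterthm}[Theorem \ref{thm: harris} and Corollary \ref{cor: betti}]\label{letterthm: C}
Suppose that $H$ has finite depth $r$. Then the conclusions of Theorem \ref{letterthm: A} hold with $m-2^{-r}$ in place of $m-1$.

Moreover, let $\mathcal X$ be a finite connected CW complex, let $\pi_1(\mathcal X)\to G$ be a homomorphism with dense image, and let $\mathcal X_n$ be the cover corresponding to $HG_n$. For $F=\mathbb{Q}$ or $\Fp$, and for each $k$, there is a constant $\gamma_k$ independent of $H$ such that
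$$b_k(\mathcal X_n;F)=\gamma_k\,|G:HG_n|+O(p^{(m-2^{-r}+\varepsilon)n})\quad\text{for all }\varepsilon>0.$$
\end{letterthm}

So, in a quasi-split semisimple group of any rank, the relative error is $O(p^{-(1-\varepsilon)n})$ for towers of type $\Gamma_1(p^n)$, and $O(p^{-(1/2-\varepsilon)n})$ for towers of type $\Gamma_0(p^n)$.

As in Marshall's work, we compare the invariants of conjugate subgroups and move through the congruence filtration step by step. The role of \eqref{free} is what one expects from the orbit method \cite{howe}: in characteristic $0$, the $H$-fixed vectors have Fourier support in $\h^\perp$, and \eqref{free} says that the translates of $\h^\perp$ cover an open set. In characteristic $p$ there are no eigenspaces to translate. Our substitute is an inequality for Heisenberg groups (Lemma \ref{lem: heisenberg}), modelled on the Stone--von Neumann argument, which counts long Jordan blocks of a central element and loses only a logarithmic factor.

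\section{Preliminaries}

\subsection{Uniform groups}

We use \cite{DDMS} for the theory of uniform groups. Write $G=\exp(L)$, where $L$ is a Lie lattice in $\g$ and the multiplication is given by the Campbell--Hausdorff series \cite[Chapter 9]{DDMS}. Then $G_n=\exp(p^nL)$. We set $h=\dim H$, so that $m=d-h$, and $H_t=H\cap G_t$.

\begin{defn}
The pair $(G,H)$ is \emph{adapted} if $H=\exp(L\cap\h)$, and if, in a basis of $L$, the multiplication is given by convergent power series with coefficients in $\Zp$.
\end{defn}

The pair $(G_t,H_t)$ is adapted for all large $t$. Indeed, $H$ agrees with $\exp(\h)$ near the identity, and replacing $L$ by $p^tL$ multiplies the coefficients of degree $s$ in the group law by $p^{t(s-1)}$.

\begin{lem}\label{lem: congruences}
Suppose that $(G,H)$ is adapted, and let $X\in p^aL$ and $Y\in p^bL$, where $a,b\geq0$. Put $x=\exp X$ and $y=\exp Y$.
\begin{enumerate}[label=(\roman*),noitemsep]
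\item $xG_n=yG_n$ if and only if $X\equiv Y\bmod p^nL$.
\item $\log(xy)\equiv X+Y\bmod p^{a+b}L$.
\item $\log(xyx^{-1}y^{-1})\equiv[X,Y]\bmod p^{a+b+\min\{a,b\}}L$.
\end{enumerate}
In particular $[G_a,G_b]\leq G_{a+b}$, and $\exp$ induces an isomorphism $p^\lambda L/p^vL\cong G_\lambda/G_v$ whenever $\lambda\leq v\leq2\lambda$.
\end{lem}

\begin{proof}
Power series over $\Zp$ preserve congruences, and inversion is $X\mapsto-X$; this gives (i). The series $\log(xy)-X-Y$ and $\log(xyx^{-1}y^{-1})-[X,Y]$ have coefficients in $\Zp$ and vanish when $X=0$ or $Y=0$. So each of their monomials involves both $X$ and $Y$. In the second series, each monomial also has degree at least $3$. This gives (ii) and (iii).
\end{proof}

\subsection{Small representations}

All representations are smooth and have coefficients in $\Fp$.

\begin{defn}
Let $\mu\geq0$. A representation $V$ of $G$ is \emph{$\mu$-small} if $\dim V^{G_v}\leq\mu p^{(d-1)v}$ for all $v\geq0$.
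\end{defn}

The next lemma is the usual proof of \eqref{eqn: harris}, with the constant made explicit. Write $\Omega=\Fp[[G]]$, and let $g_1,\dots,g_d$ be the exponentials of a basis of $L$. The graded ring of $\Omega$ with respect to its maximal ideal is $\Fp[x_1,\dots,x_d]$, where $x_a=\gr(g_a-1)$ \cite[Theorem 7.24]{DDMS}.

\begin{lem}\label{lem: cyclic}
Let $0\neq\alpha\in\Omega$, and let $V$ be the Pontryagin dual of $\Omega/\Omega\alpha$. Then $V$ is $\ord(\alpha)$-small. For each open subgroup $K$, the kernel and cokernel of right multiplication by $\alpha$ on $\Fp[K\backslash G]$ both have dimension $\dim V^K$.
\end{lem}

\begin{proof}
The space $V^K$ is dual to $(\Omega/\Omega\alpha)_K=\Fp[K\backslash G]/\Fp[K\backslash G]\alpha$, which proves the second statement. Now take $K=G_v$ and $q=p^v$. Since $(g_a-1)^q=g_a^q-1$, we have
$$\dim V^{G_v}\leq\dim\Fp[x_1,\dots,x_d]/(\gr\alpha,x_1^q,\dots,x_d^q).$$
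Let $x_1^{e_1}\cdots x_d^{e_d}$ be the leading monomial of $\gr\alpha$ in some monomial order. The quotient is spanned by the monomials which have all exponents less than $q$ and are not divisible by this one. There are at most $(e_1+\dots+e_d)q^{d-1}=\ord(\alpha)q^{d-1}$ of them.
\end{proof}

The following is well known: see e.g.\ \cite[\S4]{BLLS}.

\begin{lem}\label{lem: monotone}
If $K\leq K'$ are open subgroups of $G$, then $\dim V^K\leq|K':K|\dim V^{K'}$.
\end{lem}

\begin{proof}
As $K'$ is a pro-$p$ group, we may assume that $K$ is normal of index $p$. For $g\in K'\setminus K$, the operator $g-1$ on $V^K$ has kernel $V^{K'}$ and satisfies $(g-1)^p=0$.
\end{proof}

\section{Commutators and Jordan blocks}

\subsection{An inequality for Heisenberg groups}

In this subsection, $W$ is a finite-dimensional $\Fp$-vector space, $z$ is a unipotent automorphism of $W$, and $\zeta=z-1$.

\begin{lem}\label{lem: jordan}
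If $z^{p^\ell}=1$ and $0\leq i\leq\ell$, then
$$\dim W\leq p^i\dim W^z+p^\ell\dim\left(\zeta^{p^i-1}W^{z^{p^i}}\right).$$
\end{lem}

\begin{proof}
The operator $\zeta$ has $\dim W^z$ Jordan blocks, each of size at most $p^\ell$. Since $W^{z^{p^i}}=\ker\zeta^{p^i}$, the last dimension in the statement is the number of blocks of size at least $p^i$.
\end{proof}

\begin{lem}\label{lem: heisenberg}
Let $g,y$ be automorphisms of $W$ which commute with $z$ and satisfy $gy=zyg$. Then, for all $b\geq1$ and $e\geq0$,
$$p^b\dim\left(\zeta^{e+bp^b}W^g\right)\leq\dim(\zeta^eW).$$
\end{lem}

\begin{proof}
Let $U$ be a complement in $\zeta^eW^g$ to the kernel of $\zeta^{bp^b}$. Then $U\subseteq W^g$ and $\dim U=\dim(\zeta^{e+bp^b}W^g)$. It suffices to show that the subspaces $y^sU\subseteq\zeta^eW$, for $0\leq s<p^b$, are linearly independent.

Suppose that $\sum_sy^sw_s=0$, with each $w_s\in U$. We have $gy^sw_s=z^sy^sw_s$. Fix $s$, and apply the operator $\prod_{t\neq s}(g-z^t)$, where $0\leq t<p^b$. This gives
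$$\prod_{t\neq s}(z^s-z^t)\,y^sw_s=0.$$
If $s-t$ has $p$-adic valuation $k$, then $z^s-z^t$ is $\zeta^{p^k}$ times a unit of $\Fp[z]$. For each $0\leq k<b$ there are $p^{b-k}-p^{b-k-1}$ such values of $t$. So the product is a unit times $\zeta^{b(p^b-p^{b-1})}$. Hence $\zeta^{bp^b}w_s=0$, and $w_s=0$ by the choice of $U$.
\end{proof}

\subsection{Removing layers of \texorpdfstring{$H$}{H}}\label{subsec: layers}

\textbf{Setup.} Let $(G,H)$ be adapted. Fix $0\neq\xi\in\h^\perp$, scaled so that $\xi(L)=\Zp$. We use the following notation here and in \S\ref{sec: growth}.

\begin{itemize}
\item $L'=L\cap\ker\xi$, and $Z\in L$ is an element with $\xi(Z)=1$. So $L=L'\oplus\Zp Z$ and $L\cap\h\subseteq L'$.
\item For $\lambda\leq v\leq2\lambda$, put $P(\lambda,v)=\exp(p^\lambda L'+p^vL)$. By Lemma \ref{lem: congruences}, this is a subgroup of index $p^{(d-1)\lambda+v}$ in $G$. It lies between $G_v$ and $G_\lambda$, so it is normalised by $G_{v-\lambda}$.
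\item $\s=\h_\xi$, $S=\exp(L\cap\s)$ and $S_t=S\cap G_t$. Then $S$ is a closed subgroup of $H$ which fixes $\xi$, so it normalises each $P(\lambda,v)$. Put $\kappa=\dim\s$ and $f=h-\kappa$.
\item $X_1,\dots,X_f$ extend a basis of $L\cap\s$ to a basis of $L\cap\h$. The functionals $\xi([X_a,-])$ are linearly independent, so we may fix $Y_1,\dots,Y_f\in L$ and $c\geq0$ such that $\xi([X_{a'},Y_a])$ is $p^c$ if $a'=a$, and $0$ otherwise.
\item Given $n\geq1$, put $\beta=c+1+\lfloor\log_p(dn)\rfloor$. So $p^cdn<p^\beta$ and $\beta=O(\log n)$.
\end{itemize}

Let $V$ be a $\mu$-small representation of $G$. The next result says that, on the long Jordan blocks of a suitable element $z$, each layer $H_s/H_{s+i}$ reduces the dimension of the invariants by a factor of almost $p^{fi}$.

\begin{propn}\label{propn: layers}
Let $i,t,R,u$ be integers with $\beta<i\leq t$, $R\geq0$ and $t+Ri\leq u\leq n$. Put
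$$z=\exp(p^uZ),\qquad y_{s,a}=\exp(p^{u-s}Y_a)\quad\text{for }s\in\{t,t+i,\dots,t+(R-1)i\},\ 1\leq a\leq f.$$
Let $N$ be a subgroup of $G_i$ which contains $P(u,u+i)$ and $S_t$, and which is normalised by $H_t$ and by each $y_{s,a}$. Then
$$\dim\left((z-1)^{p^i-1}V^{H_tN}\right)\leq p^{-fR(i-\beta)}\dim V^{H_{t+Ri}N}.$$
\end{propn}

\begin{proof}
Let $\Gamma$ be the quotient by $N$ of the normaliser of $N$ in $G_i$. It acts on the finite-dimensional space $V^N$, and contains the images of $H_t$ and of the $y_{s,a}$. Since $[G_u,G_i]\leq G_{u+i}\leq N$, the element $z$ defines a central element of $\Gamma$, and $z^{p^i}=1$ there.

Fix $s$ as in the statement, so that $s\geq i$ and $u-s\geq i$. Let $X\in L\cap\h$ and $x=\exp(p^sX)$. By Lemma \ref{lem: congruences}, the commutator of $x$ and $y_{s,a}$ is $\exp(p^u[X,Y_a])$ modulo $G_{u+i}$. As $N$ contains $P(u,u+i)$, we get
\begin{equation}\label{eqn: commutator}
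x\,y_{s,a}\,x^{-1}y_{s,a}^{-1}=z^{\xi([X,Y_a])}\quad\text{in }\Gamma.
\end{equation}

For $0\leq a\leq f$, let $K_{s,a}$ be the subgroup generated by $N$, $H_{s+i}$ and the elements $\exp(p^sX_{a'})$ with $a'>a$. The group $H_s/H_{s+i}$ is abelian, and is generated by $S_s\leq N$ together with all the $\exp(p^sX_{a'})$. So
$$H_sN=K_{s,0}\geq K_{s,1}\geq\dots\geq K_{s,f}=H_{s+i}N,$$
and $H_s$ normalises each term. For $a\geq1$, \eqref{eqn: commutator} shows that $y=y_{s,a}$ centralises $K_{s,a}/N$, and that $g=\exp(p^sX_a)$ satisfies $gy=z^{p^c}yg$ in $\Gamma$.

We may therefore apply Lemma \ref{lem: heisenberg} to $g$, $y$ and $z^{p^c}$ acting on $W=V^{K_{s,a}}$, for which $W^g=V^{K_{s,a-1}}$. Take $b=i-\beta$, and write $\omega=(z^{p^c}-1)^{bp^b}$. The lemma gives
$$p^b\dim\left(\omega^{k+1}V^{K_{s,a-1}}\right)\leq\dim\left(\omega^kV^{K_{s,a}}\right)\quad\text{for all }k\geq0.$$
Combining these inequalities over the $fR$ pairs $(s,a)$, we obtain
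$$p^{bfR}\dim\left(\omega^{fR}V^{H_tN}\right)\leq\dim V^{H_{t+Ri}N}.$$
Finally, $\omega^{fR}$ is a power of $z-1$. Since $Rb\leq n$, its exponent is $p^cfRb\,p^b\leq p^cdn\,p^{i-\beta}<p^i$. So $\omega^{fR}$ divides $(z-1)^{p^i-1}$, and the result follows.
\end{proof}

\section{The growth of invariants}\label{sec: growth}

This section is devoted to the proof of our main estimate.

\subsection{Statement and first reductions}

\begin{thm}\label{thm: main}
Suppose that $H$ has finite depth $r$, and let $\varepsilon>0$. Then there exists $C=C(G,H,\varepsilon)$ such that
$$\dim V^{HG_n}\leq C\mu\,p^{(m-2^{-r}+\varepsilon)n}$$
for all $n\geq0$, all $\mu\geq0$ and all $\mu$-small representations $V$ of $G$.
\end{thm}

Any bounded range of $n$ is covered by the inequality $\dim V^{HG_n}\leq\mu p^{(d-1)n}$. Also, for fixed $t$, the restriction of $V$ to $G_t$ is $\mu p^{(d-1)t}$-small, and $V^{HG_n}\subseteq V^{H_tG_n}$. So, \textbf{for the remainder of \S\ref{sec: growth}}, we may assume that $(G,H)$ is adapted and that $n$ is large. Implied constants will not depend on $n$, $\mu$ or $V$.

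\subsection{Subgroups of depth zero}

\begin{propn}\label{propn: depth zero}
If $H$ satisfies \eqref{free}, then $\dim V^{HG_n}\leq\mu\,p^{(m-1)n+O(n^{2/3}\log n)}$.
\end{propn}

\begin{proof}
Use the setup of \S\ref{subsec: layers} with $\h_\xi=0$, so that $S=1$ and $f=h$. Put $i=\lceil n^{1/3}\rceil$ and $j=i^2$. As $n$ is large, $i>\beta$ and $2j\leq n$. Define
$$D(u)=\dim V^{H_jG_u}.$$
Since $V^{HG_n}\subseteq V^{H_jG_n}$, it is enough to bound $D(n)$. The advantage of $H_j$ over $H$ is that it centralises every quotient $G_u/G_{u+j}$.

Suppose that $j\leq u\leq n-j$, and let $K=H_jP(u,u+j)$. The subgroup $P(u,u+j)\cap H_jG_{u+j}$ contains $H_uG_{u+j}$, so
$$|K:H_jG_{u+j}|\leq|P(u,u+j):H_uG_{u+j}|=p^{(d-1-h)j}=p^{(m-1)j}.$$
By Lemma \ref{lem: monotone}, $D(u+j)\leq p^{(m-1)j}\dim V^K$.

The element $z=\exp(p^uZ)$ normalises $K$, and $z^{p^j}\in K$. Moreover $\langle K,z\rangle=H_jG_u$, and $\langle K,z^{p^i}\rangle=H_jN$ where $N=P(u,u+i)$. So Lemma \ref{lem: jordan} gives
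$$\dim V^K\leq p^iD(u)+p^j\dim\left((z-1)^{p^i-1}V^{H_jN}\right).$$
As $N$ is normal in $G_i$, Proposition \ref{propn: layers} applies with $t=j$ and $R=\lfloor(u-j)/i\rfloor$. We have $R(i-\beta)\geq u-j-i-\beta n/i$ and $G_{u+i}\leq N$. Hence
$$\dim\left((z-1)^{p^i-1}V^{H_jN}\right)\leq p^{-hR(i-\beta)}\mu\,p^{(d-1)(u+i)}\leq\mu\,p^{(m-1)u+E},$$
where $E=(d-1)i+h(j+i+\beta n/i)=O(n^{2/3}\log n)$.

Writing $\rho(u)=p^{-(m-1)u}D(u)$, these three inequalities combine to give
\begin{equation}\label{eqn: recursion}
\rho(u+j)\leq p^i\rho(u)+\mu\,p^{j+E}.
\end{equation}
Choose $u_0\equiv n\bmod j$ with $j\leq u_0<2j$. Since $V$ is $\mu$-small, $\rho(u_0)\leq\mu p^{hu_0}\leq\mu p^{2hj}$. We reach $n$ from $u_0$ by at most $n/j$ applications of \eqref{eqn: recursion}, and so
$$\rho(n)\leq\mu\,p^{in/j}\left(p^{2hj}+np^{j+E}\right)\leq\mu\,p^{O(n^{2/3}\log n)}.\qedhere$$
\end{proof}

This proves Theorem \ref{thm: main} when $r=0$, which is all that Theorems \ref{letterthm: A} and \ref{letterthm: B} require.

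\subsection{Subgroups of positive depth}

Now let $r\geq1$, and use the setup of \S\ref{subsec: layers} with $\xi$ chosen so that $S$ has depth $r-1$. We will compare $HG_n$ with $SG_t$, for $t$ close to $n/2$, through a family of intermediate subgroups.

For an open subgroup $K$, put $\varphi(K)=\dim V^K/|G:K|$. By Lemma \ref{lem: monotone}, $\varphi(K)\leq\varphi(K')$ whenever $K\leq K'$. We fix the parameters
$$i=\lceil n^{1/4}\rceil,\qquad\ell=i^2,\qquad\Delta=i^3,\qquad j=2\Delta.$$
As $n$ is large, $i>\beta$ and $2j\leq n$.

For integers satisfying $j\leq t\leq\lambda\leq v\leq t+\lambda$, both $S$ and $H_t$ normalise $P(\lambda,v)$, so that
$$K(t,\lambda,v)=S_jH_tP(\lambda,v)$$
is a subgroup of $G_j$. We have $S_jH_t\cap P(\lambda,v)=H_\lambda$, which has index $p^{\kappa(t-j)+h(\lambda-t)}$ in $S_jH_t$. It follows that
\begin{equation}\label{eqn: index}
\log_p|G:K(t,\lambda,v)|=(m-1)\lambda+v+ft+\kappa j.
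\end{equation}
For $t\geq j$ and $2t\leq v\leq n$, write $\psi(v,t)=\varphi(K(t,v-t,v))$.

\begin{lem}\label{lem: step}
If $t\geq j$ and $2t+2j\leq v\leq n$, then
$$\psi(v,t)\leq p^{i-\ell}\,\psi(v-\ell,t)+p^{i+f\beta\Delta/i}\,\psi(v-\ell,t+\Delta).$$
\end{lem}

\begin{proof}
Put $\lambda=v-t$ and $u=v-\ell$, so that $t+\Delta\leq\lambda\leq u$. Let
$$K=K(t,\lambda,v),\qquad N=K(t+\Delta,\lambda,u+i),\qquad z=\exp(p^uZ).$$
Since $[G_u,G_j]\leq G_v$, the element $z$ normalises $K$. We have $z^{p^\ell}\in K$, $\langle K,z\rangle=K(t,\lambda,u)$ and $\langle K,z^{p^i}\rangle=K(t,\lambda,u+i)=H_tN$.

We check that $N$ satisfies the hypotheses of Proposition \ref{propn: layers} with $R=\Delta/i$. It lies in $G_i$ and contains $P(u,u+i)$ and $S_t$. It is normalised by $H_t$, because $H_t$ normalises $H_{t+\Delta}$ and $P(\lambda,u+i)$, and $[H_t,S_j]\leq H_{t+j}\leq N$.

Now let $y=\exp(p^wY_a)$ be one of the elements $y_{s,a}$. Then $w\geq u-t-\Delta+i$. Using $v\geq2t+2j$, this implies
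$$w+t+\Delta\geq u+i,\qquad w\geq t+\Delta,\qquad w+j\geq\lambda.$$
By the first inequality, $y$ commutes modulo $G_{u+i}$ with the subgroup $H_{t+\Delta}P(\lambda,u+i)$ of $G_{t+\Delta}$. For $\sigma\in S_j$, Lemma \ref{lem: congruences}(ii) gives
$$\log(\sigma y\sigma^{-1}y^{-1})\equiv p^w(\Ad\sigma-1)Y_a\bmod p^{2w}L.$$
Here $2w\geq u+i$, and $(\Ad\sigma-1)Y_a\in p^jL\cap\ker\xi=p^jL'$ because $\sigma$ fixes $\xi$. So this commutator lies in $P(\lambda,u+i)$. Hence $y$ normalises $N$.

Since $H_{t+\Delta}N=N$, Lemma \ref{lem: jordan} and Proposition \ref{propn: layers} now give
$$\dim V^K\leq p^i\dim V^{K(t,\lambda,u)}+p^{\ell-f\Delta+f\beta\Delta/i}\dim V^N.$$
By \eqref{eqn: index}, $|G:K(t,\lambda,u)|=p^{-\ell}|G:K|$ and $|G:N|=p^{i-\ell+f\Delta}|G:K|$. Therefore
$$\varphi(K)\leq p^{i-\ell}\varphi(K(t,\lambda,u))+p^{i+f\beta\Delta/i}\varphi(N).$$
It remains to note that $K(t,\lambda,u)\leq K(t,u-t,u)$ and $N\leq K(t+\Delta,u-t-\Delta,u)$.
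\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We use induction on $r$, starting from Proposition \ref{propn: depth zero}. Let $r\geq1$, and fix $0<\theta<2^{-(r-1)}$. The theorem for $S$ gives a constant $C$ such that $\varphi(SG_t)\leq C\mu p^{-\theta t}$ for all $t$.

Starting from $\psi(n,j)$, apply Lemma \ref{lem: step} repeatedly, until every term $\psi(v,t)$ that appears has $v<2t+2j$. Each application lowers $v$ by $\ell$, so we end with at most $2^{n/\ell}$ terms. For each of them, $K(t,v-t,v)\leq SG_t$, and so
$$\psi(v,t)\leq C\mu\,p^{-\theta t}\leq C\mu\,p^{j-\theta v/2}.$$
Consider a term reached by choosing the first summand $a$ times and the second $a'$ times. Then $v=n-\ell(a+a')$ and $t=j+\Delta a'$. In particular $i(a+a')\leq n/i$ and $a'\leq n/\Delta$. So the coefficient of this term is at most $p^{-\ell a+(1+f\beta)n/i}$. Also
$$\ell a+\frac{\theta v}{2}\geq\frac{\theta}{2}(n-\ell a')\geq\frac{\theta n}{2}-\frac ni.$$
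Adding up all the terms, we find that $\psi(n,j)\leq C\mu\,p^{-\theta n/2+O(n^{3/4}\log n)}$.

Finally, $H_jG_n\leq K(j,n-j,n)$, and hence
$$\dim V^{HG_n}\leq\dim V^{H_jG_n}=p^{mn+hj}\varphi(H_jG_n)\leq p^{mn+hj}\psi(n,j).$$
As $\theta/2$ can be taken arbitrarily close to $2^{-r}$, this completes the proof.
\end{proof}

\section{Iwasawa modules}

We return to an arbitrary uniform group $G$ and closed subgroup $H$, and write $\Lambda=\cO[[G]]$.

\subsection{Harris's formula}

Suppose throughout this subsection that $H$ has finite depth $r$. Fix $\varepsilon>0$, and put $K_n=HG_n$ and $e_n=p^{(m-2^{-r}+\varepsilon)n}$. The passage from cyclic modules to general complexes is standard (compare \cite{CE,marshall-GL2,BLLS}), and we include it for completeness.

\begin{propn}\label{propn: complexes}
Let $C_\bullet$ be a complex of finitely generated free $\Lambda$-modules. Then, for each $k$,
$$\dim H_k((C_\bullet)_{K_n})=\rank(H_k(C_\bullet))\,|G:K_n|+O(e_n).$$
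\end{propn}

\begin{proof}
We first show that every finitely generated module $M$ satisfies
\begin{equation}\label{eqn: H0}
\dim M_{K_n}=\rank(M)\,|G:K_n|+O(e_n).
\end{equation}
Suppose that $M=\Lambda/\Lambda\alpha$ with $\alpha\neq0$. If $\cO=\Fp$, then \eqref{eqn: H0} follows from Lemma \ref{lem: cyclic} and Theorem \ref{thm: main}. If $\cO=\Zp$, dividing $\alpha$ by a power of $p$ does not change $\Qp\otimes M_{K_n}$, so we may assume that $\alpha\notin p\Lambda$. The rank of $M_{K_n}$ is then at most the $\Fp$-dimension of $(M/pM)_{K_n}$, which is $O(e_n)$ by the previous case.

A finitely generated torsion module is a quotient of a finite direct sum of such cyclic modules, so it also satisfies \eqref{eqn: H0}. If $M$ has rank $s$ then, as $\Lambda$ is a Noetherian domain, there are homomorphisms $\Lambda^s\to M$ and $M\to\Lambda^s$ with torsion cokernels. Taking coinvariants is right exact, so these give the upper and lower bounds in \eqref{eqn: H0} respectively.

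Now let $\partial_k:C_k\to C_{k-1}$ be the differentials. Then
$$\dim H_k((C_\bullet)_{K_n})=\dim(\coker\partial_{k+1})_{K_n}+\dim(\coker\partial_k)_{K_n}-\dim(C_{k-1})_{K_n}.$$
The ranks of $H_k(C_\bullet)$, $\coker\partial_{k+1}$, $\coker\partial_k$ and $C_{k-1}$ satisfy the same identity, so the result follows from \eqref{eqn: H0}.
\end{proof}

\begin{thm}\label{thm: harris}
If $M$ is a finitely generated $\Lambda$-module, then $\dim M_{K_n}=\rank(M)\,|G:K_n|+O(e_n)$, and $\dim H_k(K_n,M)=O(e_n)$ for each $k\geq1$.
\end{thm}

\begin{proof}
Apply Proposition \ref{propn: complexes} to a resolution of $M$ by finitely generated free $\Lambda$-modules. This computes $H_k(K_n,M)$, since $\Lambda$ is free over $\cO[[K_n]]$.
\end{proof}

\begin{cor}\label{cor: betti}
In the situation of Theorem \ref{letterthm: C}, $b_k(\mathcal X_n;F)=\gamma_k|G:K_n|+O(e_n)$, where $\gamma_k$ does not depend on $H$.
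\end{cor}

\begin{proof}
Take $\cO=\Zp$ if $F=\mathbb{Q}$, and $\cO=\Fp$ if $F=\Fp$. Let $C_\bullet$ be the cellular chain complex of the universal cover of $\mathcal X$, with scalars extended to $\Lambda$. Then $(C_\bullet)_{K_n}$ is the chain complex of $\mathcal X_n$ over $\cO$, and we may take $\gamma_k=\rank H_k(C_\bullet)$.
\end{proof}

When $F=\mathbb{Q}$, the constant $\gamma_k$ is the $k$th $L^2$-Betti number of the cover corresponding to the kernel of $\pi_1(\mathcal X)\to G$ \cite[\S2]{BLLS}. We have now proved Theorems \ref{letterthm: A} and \ref{letterthm: C}.

\begin{rks}\label{rks: sharpness}
Let $1\neq g\in G$, and consider the torsion module $M=\Lambda/\Lambda(g-1)$. For any closed subgroup $H$, $\dim M_{HG_n}$ is the number of orbits of $g$ on $HG_n\backslash G$.
\begin{enumerate}[label=(\roman*)]
\item These orbits have size at most $p^n$, so $\dim M_{HG_n}\geq p^{-n}|G:HG_n|$. Thus the exponent $m-1$ can never be lowered.
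\item Let $G$ be the group of maps $x\mapsto ax+b$ with $a\in1+p^2\Zp$ and $b\in\Zp$. Let $H$ be the stabiliser of $0$, with topological generator $g$. Then \eqref{free} holds and $m=1$, but $g$ has more than $n$ orbits on $\mathbb{Z}/p^n\mathbb{Z}$. So we cannot take $\varepsilon=0$ in Theorem \ref{letterthm: A}.
\item Let $G$ be open in $SL_2(\Zp)$, let $H$ be its upper triangular subgroup, and let $g\in H$ be unipotent. Then $g$ fixes every point of $\mathbb{P}^1(\mathbb{Z}/p^n\mathbb{Z})$ which is congruent to the base point modulo $p^{\lceil n/2\rceil}$. So the exponent $m-\frac12$ of Theorem \ref{letterthm: C} is attained in depth $1$.
\item If $\h$ contains a non-zero ideal of $\g$, then some $g\neq1$ acts trivially on $H\backslash G$, and there is no saving. So finite depth is necessary in Theorem \ref{letterthm: C}.
\end{enumerate}
\end{rks}

\subsection{Necessity of the stabiliser condition}

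We will use two facts about an analytic map $\Phi$ from a compact $p$-adic manifold to $\Zp^d$. The first is Sard's theorem: the critical values of $\Phi$ form a set of measure zero \cite[\S10.1]{bourbaki}. The second is due to Denef and van den Dries \cite{DvdD}: the image of $\Phi$ is subanalytic, and so, if $\nu_s$ denotes the number of its residue classes modulo $p^s$, then $\sum_s\nu_sT^s$ is a rational function of $T$.

Write $L^*=\mathrm{Hom}(L,\Zp)\subseteq\g^*$, equipped with the coadjoint action of $G$.

\begin{lem}\label{lem: counting}
Suppose that $H$ does not satisfy \eqref{free}. Let $\nu_s$ be the size of the image of $G\cdot(L^*\cap\h^\perp)$ in $L^*/p^sL^*$. Then $\nu_s=O(p^{(d-\eta)s})$ for some $\eta>0$.
\end{lem}

\begin{proof}
Our assumption implies that $\h\neq0$, so $\h_\xi\neq0$ for all $\xi\in\h^\perp$, including $\xi=0$. Consider the action map $\Phi:G\times(L^*\cap\h^\perp)\to L^*$. The image of its differential at $(g,\xi)$ is $g\cdot(\h^\perp+\g\cdot\xi)$, whose annihilator in $\g$ is $\Ad(g)\h_\xi\neq0$. So every point is critical, and the image of $\Phi$ is a compact set of measure zero. This means that $\nu_sp^{-ds}\to0$. A sequence with rational generating function which tends to zero must do so exponentially.
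\end{proof}

\begin{thm}\label{thm: equivalence}
Statements (a), (b) and (c) of Theorem \ref{letterthm: B} are equivalent.
\end{thm}

\begin{proof}
The implication (a)$\implies$(b) follows from Lemma \ref{lem: cyclic} and Theorem \ref{thm: main}. If (b) holds and $\alpha\neq0$ annihilates $\Fp[HG_n\backslash G]$, then $|G:HG_n|\leq C\ord(\alpha)p^{(m-1+\varepsilon/2)n}$ for a suitable constant $C$, and this gives (c).

Now suppose that (a) fails. Let $n$ be large and $s=\lfloor n/3\rfloor$. Then $H$ contains $\exp(p^{n-s}(L\cap\h))$. By Lemma \ref{lem: congruences}, applied to a fixed adapted pair $(G_t,H_t)$, the map $X\mapsto\exp(p^{n-s}X)$ induces a $G$-equivariant isomorphism
$$L/p^sL\cong A:=G_{n-s}/G_n.$$
We use it to identify the complex characters of $A$ with the elements of $L^*/p^sL^*$.

A character of $A$ which occurs in $\mathbb{C}[HG_n\backslash G]$ is trivial on the stabiliser of some point, and hence on the image of $\Ad(g)(L\cap\h)$ for some $g\in G$. Since $L\cap\h$ is a direct summand of $L$, such a character lifts to an element of $g\cdot(L^*\cap\h^\perp)$. So at most $\nu_s$ distinct characters occur. The permutation matrices by which $A$ acts on $HG_n\backslash G$ therefore span a space of dimension at most $\nu_s$ over $\mathbb{C}$. As they have integer entries, the same bound holds over $\Fp$.

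Let $Q=\lfloor\nu_s^{1/d}\rfloor$, and consider the $(Q+1)^d>\nu_s$ elements
$$(g_1^{p^{n-s}}-1)^{k_1}\cdots(g_d^{p^{n-s}}-1)^{k_d}\in\Fp[G_{n-s}],\qquad0\leq k_1,\dots,k_d\leq Q.$$
Some non-trivial linear combination $\alpha$ of them annihilates $\Fp[HG_n\backslash G]$. Their symbols in $\gr\Omega$ are distinct monomials of degree at most $dQp^{n-s}$. Hence $\alpha\neq0$, and by Lemma \ref{lem: counting},
$$\ord(\alpha)\leq dQp^{n-s}=O(p^{n-\eta s/d}).$$
So (c) fails for every $\varepsilon<\eta/(3d)$.
\end{proof}

\begin{rks}
$ $
\begin{enumerate}[label=(\roman*)]
\item For any $H$, the endomorphism algebra of the vector space $\Fp[HG_n\backslash G]$ has dimension $O(p^{2mn})$. Counting monomials in the $g_a-1$ as above, we find a non-zero annihilating element of order $O(p^{2mn/d})$. So the number $2^{-r}$ in Theorem \ref{thm: main} cannot be replaced by anything larger than $2m/d$. For the stabiliser of a line in $SL_N$, this bound is $2/(N+1)$. Hence no positive saving in Theorem \ref{thm: main} is valid for all subgroups of finite depth at once.
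\item The elements $\alpha$ constructed above vary with $n$. We do not know which subgroups of positive depth satisfy the conclusion of Theorem \ref{letterthm: A} for each fixed module, with no control on the implied constant.
\end{enumerate}
\end{rks}

\end{document}
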